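\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}\def\C{\mathbb C}
\def\Hs{\mathcal H}\def\Ks{\mathcal K}\def\As{\mathcal A}
\def\Ns{\mathcal N}\def\Ts{\mathcal T}
\def\eps{\varepsilon}
\def\avg#1{\langle #1\rangle}
\def\vol{\operatorname{vol}}\def\dist{\operatorname{dist}}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}

\title{\bf KAM tori in closely packed planetary systems,\\
down to the resonance overlap spacing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study how large the masses can be in Arnold's theorem on planetary
motions. The model is the complete planar Newtonian problem of a star and $N$
planets, with masses of order $\mu$ and relative orbital spacings of order
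$\delta\ll1$. For every $N$, all mass ratios and every $\eta>0$, we prove that
if $\mu\le\delta^{4+\eta}$, then near most values of the mean motions there is
a set of positive measure of nearly circular quasi-periodic solutions. This
reaches the spacing exponent $1/4$ predicted by the overlap of three-planet
resonances. For two planets we prove that the exact exponent is Wisdom's $2/7$.
If $\mu\le\delta^{7/2+\eta}$, a random nearly circular initial condition lies
on a KAM torus with probability tending to one. If
$\delta^{7/2}\ll\mu\le\delta^{3+\eta}$, the rescaled relative eccentricity
converges in law to the modulus of a planar random walk.
\end{abstract}

\section{Introduction}

The stability of planetary systems is the problem for which much of Hamiltonian
perturbation theory was created. KAM theory gives a positive answer, for many
initial conditions, when the planets are light enough. Whether this answer
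bears on observed systems depends on the meaning of ``light enough''. The
question has become more pressing with the discovery of many extrasolar systems
whose planets move on nearly circular, nearly coplanar and closely spaced
orbits.

The existence of a set of positive measure of quasi-periodic planetary motions
was stated by Arnold \cite{arn}, who proved it for two planets in the plane.
The general proof is due to Herman and F\'ejoz \cite{fej} and to Chierchia and
Pinzari \cite{cp}. In these works the semi-major axes are fixed first, and the
masses must then lie below an unspecified threshold. In \cite{pin} the
threshold is a power of the ratio of the semi-major axes, but the orbits are
widely separated. Computer-assisted proofs do reach realistic masses, for one
system at a time and in truncated secular or restricted models (see
\cite{lg,cc}). Our starting point is the proof of this kind given by
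Mastroianni and Locatelli \cite{ml} for the innermost planet of
$\upsilon$-Andromed\ae. As far as we know, no result determines how the true
threshold scales with the geometry of the system in the complete equations.

Astronomers have precise predictions for this scaling, based on Chirikov's
criterion \cite{chi}: tori should survive until the resonances overlap. Let
$\mu$ be the order of the planet-to-star mass ratios and $\delta$ that of the
relative spacings. For two planets Wisdom \cite{wis} found the critical spacing
$\delta\sim\mu^{2/7}$ (see also \cite{dqt,dph}). With more planets, the
three-planet resonances overlap first \cite{qui}. Petit, Pichierri, Davies and
Johansen \cite{ppdj} located their overlap at $\delta\sim\mu^{1/4}$. Both laws
are supported by numerical integrations, but their derivations are heuristic.
For the rigorous status of the criterion, and for model problems where it can
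be checked, see \cite{fg}.

In the present work we consider the planar problem, with no averaging or
truncation of the model and with arbitrary mass ratios. We obtain two results.
\begin{itemize}
\item For any number of planets, Arnold's theorem holds as soon as
$\mu\le\delta^{4+\eta}$, and it holds near most values of the mean motions
(Theorem~\ref{thm:N}). In particular, the exponent does not depend on the
number of planets.
\item For two planets, Wisdom's exponent is exact (Theorem~\ref{thm:2}). When
$\mu\le\delta^{7/2+\eta}$, most motions starting with eccentricities of order
$\mu/\delta^2$ are quasi-periodic and keep this order forever. When
$\delta^{7/2}\ll\mu\le\delta^{3+\eta}$, the fraction keeping this order tends
to zero.
\end{itemize}
These are asymptotic statements as $\delta\to0$, and we do not compute the
constants. For $N\ge3$ we prove only the stable side of the $1/4$ law, and we
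obtain positive measure, not almost full measure, in phase space.

The main obstacle is that the perturbation is analytic only in a strip of width
$\delta$. A general KAM theorem then loses a power of $\delta$ which grows with
$N$. We follow instead, along a normalization algorithm, the sum of the
\emph{square roots} of the Fourier coefficients. This is Chirikov's total width
of the resonances. At each step we shrink the domain and remove the harmonics
that are no longer resonant, as in Koch's renormalization \cite{koch}. The key
fact is that, for most frequencies, the total width shrinks in proportion to
the domain. We deduce it from a count of the resonances generated by two-body
interactions. The count uses the non-divergence theorem of Kleinbock and
Margulis \cite{km}, a destabilizing subspace in the spirit of \cite{bds}, and
the transference idea of Beresnevich and Velani \cite{bv}. Flows of lattices
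were used in KAM theory, in a different way, in \cite{kldm}.

Section~\ref{sec:model} introduces the model and its limit for small spacing.
The count of resonances is carried out in Section~\ref{sec:count}.
Section~\ref{sec:N} describes the normalization algorithm and ends with the
theorem for $N$ planets. Section~\ref{sec:2} treats the two-planet problem on
both sides of the threshold and ends with the corresponding theorem.

\section{The Hamiltonian model of a closely packed planetary system}
\label{sec:model}

\subsection{Rescaled variables and Hill's limit}

The star has mass $1$, the planets have masses $\mu m_1,\dots,\mu m_N$ with
$m_j>0$ fixed, and the gravitational constant is $1$. In heliocentric canonical
variables, with momenta and energy divided by $\mu$, the Hamiltonian is
\begin{equation}\label{ham}
\sum_j\Big(\frac{|\mathbf p_j|^2}{2\beta_j}-\frac{m_j}{|\mathbf r_j|}\Big)
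+\mu\sum_{i<j}F_{ij},\qquad
F_{ij}=\mathbf p_i\cdot\mathbf p_j-\frac{m_im_j}{|\mathbf r_i-\mathbf r_j|},
\end{equation}
where $\beta_j=m_j/(1+\mu m_j)$ and $\mathbf r_j,\mathbf p_j\in\R^2$. Let
$a_j,e_j,\lambda_j,\varpi_j$ be the usual elements. We use the Poincar\'e
variables $\Lambda_j,\lambda_j$ and
$z_j=\Lambda_j^{1/2}(1-(1-e_j^2)^{1/2})^{1/2}e^{i\varpi_j}$.

Fix a closed cube $X\subset\{x\in\R^N:x_1>\dots>x_N\}$. To $x\in X$ we attach
the mean motions
$$n_j(x)=1+\delta x_j$$
and the corresponding Keplerian actions $\Lambda^*(x)$. Throughout,
$\mu\le\delta^3$, and $o(1)$ refers to the limit $\delta\to0$. Put
$\Lambda=\Lambda^*(x)+\delta I$ and $z=\delta\zeta$, and take $\delta t$ as
time. The Hamiltonian becomes
\begin{equation}\label{resc}
\Hs=h(I)+\eps F(I,\lambda,\zeta,\bar\zeta),\qquad \eps=\mu/\delta^2,\qquad
F=\sum_{i<j}F_{ij}.
\end{equation}
Here $(I,\lambda)$ are conjugate,
$\dot\zeta=-i\delta^{-1}\partial_{\bar\zeta}\Hs$, and
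$$
h(I)=\omega(x)\cdot I-\sum_j\frac{3I_j^2}{2m_j}+O(\delta|I|^2),\qquad
\omega_j(x)=\delta^{-1}+x_j .
$$
The angular momentum $\sum I_j-\delta|\zeta|^2$ is conserved. Hence only
monomials $I^\alpha\zeta^\beta\bar\zeta^{\beta'}e^{ik\cdot\lambda}$ with
$\sum k_j+|\beta|-|\beta'|=0$ occur (d'Alembert rule). In complex domains,
$\zeta$ and $\bar\zeta$ are independent variables.

\begin{lemma}\label{lem:hill}
Let $\psi=\lambda_i-\lambda_j$ with $|\Re\psi|\le\pi$, and let $F^0_{ij}(\psi)$
be the value of $F_{ij}$ at $I=\zeta=0$. There is $c>0$ such that $F_{ij}$ is
holomorphic for $x$ in the complex $c$-neighbourhood of $X$,
$|I|,|\zeta|,|\bar\zeta|,|\Im\lambda_j|<c$ and
$|\Im\psi|<c(\delta+|\Re\psi|)$. In this domain
\begin{equation}\label{bounds}
|F^0_{ij}|\le\frac{C}{\delta+|\psi|},\qquad
|F_{ij}-F^0_{ij}|\le\frac{C\delta}{(\delta+|\psi|)^2}.
\end{equation}
Put $E_j=\sqrt{2/m_j}\,\zeta_j$, $E=(E_j-E_i)e^{-i\lambda_j}$ and
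$d_{ij}=\frac23(x_i-x_j)$. At $I=0$ and $\psi=\delta\tau$,
\begin{equation}\label{kernel}
\delta F_{ij}\longrightarrow
-m_im_j\big[(d_{ij}-\Re E)^2+(\tau+2\Im E)^2\big]^{-1/2}.
\end{equation}
For $I\ne0$ the same holds with each $x_j$ replaced by $x_j-3I_j/m_j$.
\end{lemma}

\begin{proof}
As a complex number, $\mathbf r_j=a_je^{i\lambda_j}(1+O(|z_j|+|\bar z_j|))$,
and similarly for its conjugate. So the squared distance is a product of two
factors. They differ from $a_i^*e^{\pm i\Re\psi}-a_j^*$ by
$O(c)(\delta+|\Re\psi|)$, where $a^*$ is the value of $a$ at $I=0$ and at the
nearest point of $X$. These two numbers have modulus comparable to
$\delta+|\Re\psi|$. Moreover, the factors and the momenta differ by $O(\delta)$
from their values at $I=\zeta=0$. This gives \eqref{bounds}. Up to
$O(\delta^2)$, planet $j$ has radius $a_j-\delta\Re(E_je^{-i\lambda_j})$ and
true longitude $\lambda_j-2\delta\Im(E_je^{-i\lambda_j})$, which gives
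\eqref{kernel}.
\end{proof}

The limit \eqref{kernel} is the classical approximation of Hill (see
\cite{hp}). By dominated convergence in $\tau$, the average over $\lambda$ at
$I=0$ satisfies
\begin{equation}\label{sec}
\avg{F-F^0}\longrightarrow\sum_{i<j}\frac{m_im_j}{2\pi^2}\int_0^{2\pi}
\log\Big(1-\frac{|E_i-E_j|}{d_{ij}}\cos\theta\Big)d\theta
=\bar F_2+\bar F_4+O(|\zeta|^6),
\end{equation}
where
$$
\bar F_2=-\sum_{i<j}\frac{m_im_j}{4\pi d_{ij}^2}|E_i-E_j|^2,\qquad
\bar F_4=-\sum_{i<j}\frac{3m_im_j}{32\pi d_{ij}^4}|E_i-E_j|^4 .
$$
All the functions involved are bounded and holomorphic. Hence such limits hold
together with derivatives, and for complex $x$ as well.

\subsection{Non-degeneracy of the secular approximation}

The kernel of $\bar F_2$ is the line $E_1=\dots=E_N$. Let
$g_0=0,g_1,\dots,g_{N-1}$ be the eigenvalues of $\bar F_2$. Let
$\sigma_0,\dots,\sigma_{N-1}$ be the squared moduli of the coordinates of
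$\zeta$ in a real orthonormal eigenbasis, and let $c^a_{ij}$ be the value of
$E_i-E_j$ on the $a$-th eigenvector. The average of $\bar F_4$ over the
arguments of these coordinates does not involve $\sigma_0$. It equals
$\frac12\sum_{a,b\ge1}B_{ab}\sigma_a\sigma_b$, where
$$
B_{ab}=-\frac{3(2-\delta_{ab})}{16\pi}\sum_{i<j}
\frac{m_im_j}{d_{ij}^4}(c^a_{ij}c^b_{ij})^2 .
$$

\begin{lemma}\label{lem:nd}
For $x$ outside an algebraic hypersurface, $\det B\ne0$, and $l\cdot g\ne0$ for
all $l\in\Z^N$ with $\sum l_a=0$ and $0<|l|\le4$.
\end{lemma}

\begin{proof}
The product of the numbers $l\cdot g$ is symmetric in the eigenvalues, so it is
a rational function of $x$. The same is true of $\det B$, as one sees by
writing the spectral projectors as Lagrange polynomials in the matrix. It is
therefore enough to find one good point. We use induction on $N$, the case
$N=2$ being immediate.

Take a good point for $N-1$ planets, and add planet $N$ at a distance
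$d\to\infty$. The matrix changes by $O(d^{-2})$. The old non-zero eigenvalues
and their eigenvectors converge, and a new eigenvalue $g_{N-1}\ne0$ tends to
$0$. This gives the non-resonance. The new eigenvector is within $O(d^{-2})$ of
a fixed vector with $E_1=\dots=E_{N-1}\ne E_N$. Thus the last row of $B$ is
$O(d^{-4})$, and its diagonal entry has exact order $d^{-4}$. The remaining
block tends to an invertible matrix, so $\det B$ has exact order $d^{-4}$.
\end{proof}

\section{Counting the resonances generated by two-body interactions}
\label{sec:count}

A harmonic produced by our algorithm is a sum of two-body harmonics, many of
whose partial sums were resonant at earlier steps. We record this history in a
tree.

Fix an integer $R$. Let $L$ be a large power of $2$, let $D_0$ be a power of
$L$, and put $D_r=D_0L^{-r}$. A \emph{tree} $T$ is a rooted tree with $n\le R$
leaves, in which every other vertex has at least two children, together with
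the following data:
\begin{itemize}
\item for each leaf $\ell$, a pair $i(\ell)<j(\ell)$ of planets and an integer
$q_\ell$ with $|q_\ell|\le R$;
\item for each vertex $v$, a vector $l_v\in\Z^N$ with $|l_v|\le R$, and a
\emph{width} $D(v)\in\{D_0,\dots,D_R\}$. The children of $v$ must have a common
width $D'(v)\ge D(v)$.
\end{itemize}
The number of trees is bounded in terms of $N$ and $R$. We denote the root by
$o$. If $T$ is a single leaf we put $\vol T=D(o)$. Otherwise, if
$T_1,\dots,T_q$ are the subtrees issuing from the children of $o$, we put
\begin{equation}\label{vol}
\vol T=\frac{D(o)}{D'(o)}\,\vol T_1\cdots\vol T_q .
\end{equation}

The secular frequencies will be represented by a measurable, possibly
discontinuous, function $\Omega:X\to\R^N$. We only assume that
\begin{equation}\label{osc}
\operatorname{osc}_Q\Omega\le L^{-2}\operatorname{side}(Q)
\quad\text{for every half-open dyadic subcube $Q$ of $X$.}
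\end{equation}
Let $\mathbf 1_j$ be the standard basis of $\Z^N$. A \emph{labelling}
$p\in\Z^n$ gives each leaf the harmonic
$k_\ell=p_\ell(\mathbf 1_{i(\ell)}-\mathbf 1_{j(\ell)})
+q_\ell\mathbf 1_{j(\ell)}$. It gives each vertex $v$ the sum $k_v$ of the
harmonics of the leaves below it. The labelling is \emph{admissible} at $x$ if
$$
k_v\ne0\quad\text{and}\quad|k_v\cdot\omega(x)+l_v\cdot\Omega(x)|\le D(v)
\qquad\text{for all }v .
$$

We use two known tools. The first is the Remez inequality: on a cube, a
polynomial $P$ of bounded degree satisfies $|P|<\epsilon\sup|P|$ on a fraction
at most $C\epsilon^{c}$ of the cube. The second is \cite[Theorem 5.2]{km}.
After a rescaling and a covering of $X$ by small balls, it gives the following.

\medskip\noindent{\bf Non-divergence.} {\it Let a Euclidean norm on $\R^n$
depend continuously on $x$ in a fixed neighbourhood of $X$. Suppose that the
squared covolume of each primitive subgroup of $\Z^n$, of any rank $j\ge1$, is
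a polynomial in $x$ of degree at most $d$, with supremum on $X$ at least
$\varrho^{2j}$. Then, for $x$ outside a set of measure $\gamma$, all non-zero
vectors of $\Z^n$ have length at least $c\varrho$, where
$c=c(\gamma,n,d,X)>0$.}

\begin{lemma}\label{lem:count}
For every $\gamma>0$ there are $C$ and $L_0$, depending only on $\gamma,R,X$,
with the following property. If $L\ge L_0$ and \eqref{osc} holds, then, for $x$
outside a set of measure $\gamma$, every tree $T$ has at most $C\vol T$
admissible labellings.
\end{lemma}

\begin{proof}
We may discard a set of arbitrarily small fixed measure for each tree.

\emph{Step 1: a function on subspaces.} Define
$$
y_v(p)=\sum_{\ell\text{ below }v}p_\ell\,(x_{i(\ell)}-x_{j(\ell)}),\qquad
A_xp=\big(y_v(p)/D(v)\big)_v .
$$
The map $A_x$ is injective. Admissibility implies
$|A_xp+\mathbf c(x)|_\infty\le1$, where
$D(v)\mathbf c_v(x)=\sum_{\ell\text{ below }v}q_\ell\,\omega_{j(\ell)}(x)
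+l_v\cdot\Omega(x)$.

For a rational subspace $V\subset\R^n$, let $w_V(x)$ be the exterior product of
the images under $A_x$ of a basis of $V\cap\Z^n$. Its norm is the covolume of
$A_x(V\cap\Z^n)$. Its coordinates are indexed by the sets $S$ of $\dim V$
vertices. Each is $\prod_{v\in S}D(v)^{-1}$ times a polynomial in $x$ with
\emph{integer} coefficients. Let $\varphi(V)$ be the largest of these products,
among the $S$ whose polynomial is not identically zero; put $\varphi(0)=1$.
Then $\varphi(V)$ is a power of $L$, and
\begin{equation}\label{cov}
c\,\varphi(V)\le\sup_X|w_V|\le C_V\,\varphi(V),
\end{equation}
with $c$ independent of $V$, and both constants independent of the widths.

Suppose that $T$ is not a leaf, and let $\varphi'$ be the same function
computed with $D(o)$ replaced by $D'(o)$. Since $y_o$ is the sum of the forms
of its children, $\varphi'$ can be computed without using the root. Filtering
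$V$ by the blocks of coordinates of $T_1,\dots,T_q$ gives block triangular
determinants. Hence $\varphi'(V)\ge\prod_i\varphi_{T_i}(V_i)$ for some rational
subspaces $V_i$. For $V=\R^n$ equality holds, with each $V_i$ the whole block.
If $y_o\not\equiv0$ on $V$, the exchange property of bases shows that some
optimal set $S$ for $\varphi'(V)$ contains $o$, because no width is smaller
than $D'(o)$. Therefore
\begin{equation}\label{root}
\varphi(V)=\frac{D'(o)}{D(o)}\,\varphi'(V)\qquad
\text{if }y_o\not\equiv0\text{ on }V .
\end{equation}
In particular $\varphi(\R^n)=1/\vol T$, by induction. We call $T$
\emph{saturated} if $\varphi(V)\ge\varphi(\R^n)$ for all $V$.

\emph{Step 2: saturated trees.} We have $|w_{\R^n}|=c_T\,\pi(x)$, where
$\pi(x)=\prod_\ell(x_{i(\ell)}-x_{j(\ell)})$ is comparable to $1$ and $c_T$ is
comparable to $\varphi(\R^n)$. In the lattice dual to $A_x\Z^n$, the primitive
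subgroup annihilating $V$ has covolume $|w_V|/|w_{\R^n}|$. Multiply all lengths
in the dual by $\pi(x)$. The squared covolumes become polynomials, and their
suprema are bounded below by \eqref{cov} and saturation. By non-divergence,
outside a small set the dual lattice has no non-zero vector shorter than $c$.
By Mahler's transference inequality, $A_x\Z^n$ then has a basis of vectors of
length at most $C$. So any cube of side $2$ contains at most
$C/|w_{\R^n}|\le C\vol T$ of its points, as required.

A tree that is not saturated has a minimal non-saturated subtree, and
admissible labellings restrict to it. It remains to prove the following: if $T$
is not saturated but all its proper subtrees are, then $T$ has no admissible
labelling outside a small set.

\emph{Step 3: the homogeneous problem.} Among the subspaces minimizing
$\varphi$, choose $V_0$ of maximal dimension. By \eqref{root} and the
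saturation of the subtrees, $\varphi(V)\ge\varphi(\R^n)$ whenever
$y_o\not\equiv0$ on $V$. (For a leaf this is trivial.) Hence $y_o\equiv0$ on
$V_0$. Also $\varphi(V)\ge L\varphi(V_0)$ for all $V\supsetneq V_0$. The
dimension of a subspace and its value of $\varphi$ depend only on which of its
polynomials vanish identically. We can thus take $V_0$ from a finite list that
is independent of the widths, and then $W=\sup_X|w_{V_0}|\le C\varphi(V_0)$.

Note also that $D(o)\le1/L$. Indeed, an optimal set for $\R^n$ contains a basis
of forms on any given $V$. If all widths were at least $1$, this would make $T$
saturated.

Put $\vartheta(x)=|w_{V_0}(x)|/W\le1$, and give $\R^n/V_0$ the norm
$$
\|p\|_x=|A_xp\wedge w_{V_0}|/W=\vartheta(x)\dist(A_xp,A_xV_0).
$$
The subgroup of rank $j$ defined by $V\supsetneq V_0$ has covolume
$\vartheta^{j-1}|w_V|/W$. Its square is a polynomial. Its supremum is at least
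$cL$, since for bounded degrees the supremum of a product of polynomials is
comparable to the product of their suprema. By non-divergence and the Remez
inequality, there is a set $G\subset X$ with small complement on which
$$
\vartheta\ge c,\qquad \|p\|_x\ge cL^{1/n}\quad
\text{for all }p\in\Z^n\setminus V_0 .
$$

\emph{Step 4: transference.} Put $\Gamma=L^{1/(2n)}$ and
$\Phi_p(x)=|(A_xp+\mathbf c(x))\wedge w_{V_0}(x)|/W$. Both $\Phi_p$ and $k_o$
depend only on the class of $p$ modulo $V_0$. We have:
\begin{itemize}
\item[(a)] if $p$ is admissible at $x$, then $\Phi_p(x)\le C$;
\item[(b)] if $x\in G$, at most one class satisfies $\Phi_p(x)\le\Gamma$;
\item[(c)] if $x\in G$, then
$|k_o\cdot\omega(x)+l_o\cdot\Omega(x)|\le CD(o)\Phi_p(x)$, because the root
coordinate vanishes on $A_xV_0$.
\end{itemize}
Fix a coordinate direction, and consider the labellings for which $k_o$ has a
non-zero component in that direction. We work on a line parallel to it. Discard
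the points lying in a dyadic interval of which less than half belongs to $G$.
Over all lines, they have measure at most $2|X\setminus G|$.

Let $p$ be admissible at a remaining point $x$. By (a) and \eqref{osc}, there
is a largest dyadic interval $Q\ni x$ on which $\Phi_p\le\Gamma$. The set
$Q\cap G$ contains two points at distance at least $|Q|/3$, and
$k_o\cdot\omega$ has slope at least $1$ in modulus. So (c) and \eqref{osc} give
$$|Q|\le C\Gamma D(o)\le CL^{-1/2}.$$
In particular $Q$ has a dyadic parent $Q^+$, and $\sup_{Q^+}\Phi_p>\Gamma$.
Freezing $\Omega$ on $Q^+$ changes $\Phi_p$ by at most
$CL^{-2}|Q^+|/D(o)\le1$, and turns $\Phi_p^2$ into a polynomial of bounded
degree. By (a) and the Remez inequality, the points of $Q$ at which some member
of the class of $p$ is admissible have measure at most
$C\Gamma^{-c}|Q\cap G|$.

The sets $Q\cap G$ arising from distinct pairs (class, $Q$) are disjoint. This
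follows from (b) if the classes differ, and from maximality if they agree.
Summing, and then integrating over the lines in each of the $N$ directions, we
find that the remaining points with an admissible labelling have measure
$O(\Gamma^{-c})$.
\end{proof}

We shall also need an elementary estimate. If $k\ne0$, $|l|\le R$ and $D=L^{-r}$
with $0\le r\le R$, then
\begin{equation}\label{single}
\big|\{x\in X:|k\cdot\omega(x)+l\cdot\Omega(x)|\le D\}\big|\le CD .
\end{equation}
To see this, work on lines along which $k\cdot\omega$ is not constant. In a
dyadic interval of relative length $\ell\ge LD$, the set has diameter
$O(\ell/L)$, by \eqref{osc}. So it meets a bounded number of the $L$ equal
subintervals. Repeating this $r$ times gives \eqref{single}.

\section{KAM stability of closely packed systems with any number of planets}
\label{sec:N}

In this Section $\mu\le\delta^{4+\eta}$. Let $L$ be the largest power of $2$
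with $L^{20}\le\delta^4/\mu$. Then
\begin{equation}\label{L}
\sqrt\eps/\delta\le L^{-10},\qquad
L\le\mu^{-1}\le(2L)^{20+80/\eta}.
\end{equation}
Let $D_0$ be the power of $L$ with $L/\delta\le D_0<L^2/\delta$. For $r\ge1$
put
$$
s_r=L^{-r},\qquad \rho_r=\min\{L^{-1},s_r/\sqrt\eps\},\qquad
\hat s_r=\sqrt\eps\,\rho_r,\qquad\text{so that }\ \hat s_r\le s_r\le\rho_r .
$$
At step $r$ the actions $I$ have size $s_r$, and $|\zeta|^2$ has size $\rho_r$.
By \eqref{L} we can fix a final step $\bar r$, depending only on $N$ and
$\eta$, such that $D_{\bar r-1}\le\delta^N/L$ and $s_{\bar r}\le\mu$.

Let $M$ be a large number, to be chosen in Subsection~\ref{sub:kam}. Terms of
size $O(\mu^M)$ are called \emph{negligible}. ``Bounded'' means bounded
independently of $\delta,\mu,x$, and $A\lesssim B$ means
$A\le C(\log L)^CB$ with $C$ bounded.

\subsection{Algorithmic construction of the normal form}

We work with real polynomials of bounded degree in $(I,\zeta,\bar\zeta)$, which
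are trigonometric polynomials of degree $\lesssim1/\delta$ in $\lambda$ and
obey the d'Alembert rule. For such a function
$f=\sum f_{k\alpha\beta\beta'}I^\alpha\zeta^\beta\bar\zeta^{\beta'}
e^{ik\cdot\lambda}$ we set
$$
[f]_r(k)=\sum_{\alpha,\beta,\beta'}|f_{k\alpha\beta\beta'}|\,
s_r^{|\alpha|}\rho_r^{(|\beta|+|\beta'|)/2},\qquad
\|f\|_r=\sum_k[f]_r(k),\qquad |f|_r=\max_k[f]_r(k).
$$
Since $\rho_r\ge s_r$, the Poisson bracket satisfies
\begin{equation}\label{pb}
[\{f,g\}]_r\lesssim(\delta s_r)^{-1}[f]_r*[g]_r ,
\end{equation}
where $*$ is convolution on $\Z^N$. The \emph{weight} of a monomial is
$|\alpha|+(|\beta|+|\beta'|)/2$. It is an integer when $k=0$.

The Hamiltonians of step $r$ are attached to the dyadic cubes $Q\subset X$ of
relative side $s_{r+1}$. If $x_Q$ is the centre of $Q$, the Hamiltonian has the
form
\begin{equation}\label{form}
\Hs^{(r)}=Z^{(r)}+f^{(r)}+O(\mu^M),\qquad
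Z^{(r)}=\omega(x_Q)\cdot I+\As^{(r)}+U^{(r)}.
\end{equation}
Here $f^{(r)}$ has zero average in $\lambda$, $\As^{(r)}$ is a Hermitian form
in $\zeta$, and $U^{(r)}$ collects the terms independent of $\lambda$ of weight
at least $2$. Constants are dropped. The remainder is estimated on the domain
$$
|I|<2^{-r}s_r,\qquad |\zeta|,|\bar\zeta|<2^{-r}\rho_r^{1/2},\qquad
|\Im\lambda|<2^{-r}\delta/L .
$$
We denote by $\Omega^{(r)}$ the ordered eigenvalues of $\As^{(r)}/\delta$.

To define $\Hs^{(1)}$, we take \eqref{resc} at $x=x_Q$. We truncate the Taylor
series at a bounded order and the Fourier series at order
$\delta^{-1}\log^2L$. By Lemma~\ref{lem:hill} the error is negligible,
$|f^{(1)}|_1\lesssim\eps$, and every harmonic of $f^{(1)}$ involves at most two
planets.

The algorithm stops on a cube if $r=\bar r$, or if the following test fails:
\begin{equation}\label{test}
\|f^{(r)}\|_r\le L^{-13}s_r^2 .
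\end{equation}
Otherwise we perform the two substeps below. They involve a bounded number of
brackets, which is known in advance. We can therefore fix $R\ge\bar r$ larger
than all the degrees, and all the numbers of leaves, that will occur. The
substeps use the bounds
\begin{equation}\label{ind}
|f^{(r)}|_r\lesssim\eps,\qquad\|U^{(r)}\|_r\lesssim s_r^2,\qquad
\partial_I^2Z^{(r)}\big|_{\zeta=0}=\operatorname{diag}(-3/m_j)+o(1)
\ \text{ for }|I|\le s_r,
\end{equation}
which are checked by induction in Subsection~\ref{sub:av}.

\subsubsection*{First substep: removal of the non-resonant harmonics}

We omit the index $r$. Call $k\ne0$ \emph{resonant} if
$|k\cdot\omega(x_Q)+l\cdot\Omega^{(r)}|\le D_r/2$ for some $|l|\le R$. Write
the Hamiltonian as $Z+P$, starting with $P=f$. Let $P^{\rm nr}$ be the part of
$P$ made of non-resonant harmonics $k\neq0$. We solve
$$\{\omega(x_Q)\cdot I+\As,\chi\}+P^{\rm nr}=0$$
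by diagonalizing $\As$ with a unitary matrix, which distorts our norms by
bounded factors only. Since $D_r\ge Ls/\delta$, we get
$[\chi]\lesssim\delta[P^{\rm nr}]/(Ls)$. With
$\mathcal L_\chi=\{\cdot,\chi\}$, the Lie series transforms $Z+P$ into $Z+P'$,
where
$$
P'=P-P^{\rm nr}+\sum_{j\ge1}\mathcal L_\chi^j
\Big(\frac{U+P}{j!}-\frac{P^{\rm nr}}{(j+1)!}\Big).
$$
By \eqref{pb}, each application of $\mathcal L_\chi$ convolves the majorant
with $[P^{\rm nr}]/(Ls^2)$. We can thus truncate the series at a bounded order,
with negligible error. By \eqref{test} and \eqref{ind},
$$
[P']\lesssim\sum_{q\ge1}s^{2-2q}[P]^{*q},\qquad
\|(P')^{\rm nr}\|\lesssim\|P^{\rm nr}\|/L .
$$
Here and below, sums over $q$ have a bounded number of terms. We repeat this
operation, with the same $Z$, a bounded number of times, until the non-resonant
part is negligible. The Hamiltonian is then $Z+\Delta^{(r)}+\tilde f$. The term
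$\Delta^{(r)}$ is independent of $\lambda$, the term $\tilde f$ has resonant
harmonics only, and
\begin{equation}\label{major}
[\Delta^{(r)}+\tilde f]_r\lesssim\sum_{q\ge1}s_r^{2-2q}[f^{(r)}]_r^{*q}.
\end{equation}
The transformation moves $I$, $\zeta$ and $\lambda$ by amounts
\begin{equation}\label{move}
\lesssim\frac{\|f^{(r)}\|_r}{s_r},\qquad
\lesssim\frac{\|f^{(r)}\|_r}{s_r\rho_r^{1/2}},\qquad
\lesssim\frac{\delta\|f^{(r)}\|_r}{s_r^2},
\end{equation}
respectively. By \eqref{test} these are much smaller than the radii of the
domain, so negligible terms remain negligible.

\subsubsection*{Second substep: translation of the actions}

As $f^{(r)}$ has zero average, only $q\ge2$ contributes to $k=0$ in
\eqref{major}. Hence
\begin{equation}\label{Delta}
\|\Delta^{(r)}\|_r\lesssim|f^{(r)}|_r\,\|f^{(r)}\|_r/s_r^2
\lesssim L^{-13}\min\{\eps,s_r^2\}\le L^{-11}\hat s_r^2 .
\end{equation}
Let $Q'\subset Q$ be a cube of the next step. By \eqref{ind} and \eqref{Delta},
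there is a real $I_*$, with $|I_*|\lesssim s_{r+1}$, such that
$\partial_I(Z^{(r)}+\Delta^{(r)})=\omega(x_{Q'})$ at $I=I_*$, $\zeta=0$. We
move the origin to $I_*$. The translates of $Z^{(r)}+\Delta^{(r)}$ and
$\tilde f$ are $Z^{(r+1)}$ and $f^{(r+1)}$. Since the degrees are bounded,
$[f^{(r+1)}]_{r+1}\lesssim[\tilde f]_r$.

\subsection{Estimates on the secular part}\label{sub:av}

The first bound in \eqref{ind} propagates by \eqref{major} and \eqref{test}.
For the others, observe that $Z^{(r)}$ is the sum of $Z^{(1)}$, translated by
$\lesssim s_2$, and of the terms $\Delta^{(i)}$ with $i<r$, each translated by
$\lesssim s_{i+1}$. These translates still satisfy \eqref{Delta}.

The function $Z^{(1)}$ is the truncation of $h+\eps\avg F$. It contributes
$\lesssim s_r^2+\eps\rho_r^2\lesssim s_r^2$ to $\|U^{(r)}\|_r$. In passing from
$\|\cdot\|_i$ to $\|\cdot\|_r$, each unit of weight gives a factor $s_r/s_i$ or
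$\hat s_r/\hat s_i$. Both are at most $\min\{1,s_r/\hat s_i\}$, so
$\Delta^{(i)}$ also contributes $\lesssim s_r^2$. Furthermore, \eqref{Delta}
bounds the coefficients of $\Delta^{(i)}$ of the types
$$
\zeta\bar\zeta,\quad I^2,\quad I\zeta\bar\zeta,\quad \zeta^2\bar\zeta^2
\qquad\text{by}\qquad
L^{-10}\sqrt\eps\,\hat s_i,\quad L^{-10},\quad L^{-10}\sqrt\eps,\quad
L^{-10}\eps,
$$
respectively. The same bounds hold for expansions about any point with
$|I|\le s_i$. This completes the proof of \eqref{ind}. Recalling \eqref{sec},
and that $\hat s_i\le\sqrt\eps$, we also obtain
\begin{equation}\label{coef}
\begin{gathered}
\As^{(r)}=\eps\big(\bar F_2+o(|\zeta|^2)\big),\\
U^{(r)}\big|_{\text{weight }2}=-\sum_j\frac{3I_j^2}{2m_j}+\eps\bar F_4
+o\big(|I|^2+\sqrt\eps\,|I||\zeta|^2+\eps|\zeta|^4\big).
\end{gathered}
\end{equation}
Here each $o(\cdot)$ denotes a polynomial of the indicated type, and the
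estimate refers to its coefficients. The same bounds give
\begin{equation}\label{dOm}
|\Omega^{(r)}|\lesssim\eps/\delta\le L^{-20},\qquad
|\Omega^{(r+1)}-\Omega^{(r)}|\lesssim\sqrt\eps\,s_r/\delta\le L^{-10}s_r .
\end{equation}

Define $\Omega(x)$ as the value of $\Omega^{(r)}$ at the last step reached
along the cubes containing $x$. A dyadic cube of relative side
$\ell\in(s_{r+2},s_{r+1}]$ lies in a single cube of step $r$. So the
oscillation of $\Omega$ on it is $\lesssim L^{-10}s_r\le L^{-8}\ell$. For
$\ell>s_2$ we use the first bound in \eqref{dOm}. Thus $\Omega$ satisfies
\eqref{osc}, whether or not the algorithm stops early.

\subsection{The total width of the resonances}

Fix $x$ outside the exceptional set of Lemma~\ref{lem:count}, and follow the
cubes containing it. We show that the test \eqref{test} never fails. More
precisely, let $\Ns_T(k)$ be the number of labellings of $T$ that are
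admissible at $x$ and have $k_o=k$. We claim that
\begin{equation}\label{width}
[f^{(r)}]_r\lesssim\sum_TA_T\,\Ns_T,\qquad
W_r:=\sum_TA_T^{1/2}\vol T\lesssim L^{-7}s_r ,
\end{equation}
for some numbers $A_T\ge0$, the sums being over trees with root width
$D_{r-1}$.

First we draw the consequence. Since $\Ns_T$ takes integer values,
\eqref{width} and Lemma~\ref{lem:count} give
$\sum_k[f^{(r)}]_r(k)^{1/2}\lesssim W_r$. Therefore
$\|f^{(r)}\|_r\lesssim W_r^2\lesssim L^{-14}s_r^2$, and the test is passed. We
also have $\|f^{(r)}\|_r\lesssim|f^{(r)}|_r^{1/2}W_r\lesssim\sqrt\eps\,W_r$.
Together these bounds give
\begin{equation}\label{l1}
\|f^{(r)}\|_r\lesssim L^{-6}s_r\hat s_r .
\end{equation}

For $r=1$ we use single leaves, with $A_T=\eps$ and $l_o=0$. Every harmonic of
$f^{(1)}$ satisfies $|k\cdot\omega|\lesssim1/\delta$, so it is admissible for
the width $D_0$. Moreover $W_1\lesssim\sqrt\eps D_0\le L^{-8}$, by \eqref{L}.
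This is where the exponent $4$ is needed: the initial total width is essentially
$\sqrt\eps/\delta=(\mu/\delta^4)^{1/2}$.

Assume \eqref{width} at step $r$. We have $|k||x-x_Q|\lesssim s_{r+1}/\delta$.
With \eqref{dOm}, this shows that every resonant harmonic satisfies
\begin{equation}\label{res}
|k\cdot\omega(x)+l\cdot\Omega(x)|\le D_r\qquad\text{for some }|l|\le R .
\end{equation}
Insert \eqref{width} in \eqref{major} and restrict to such $k\ne0$. The terms
with $q=1$ are counted by the old trees, with the data at the root replaced by
$(D_r,l)$. For $q\ge2$, the term $\Ns_{T_1}*\dots*\Ns_{T_q}$ is counted by the
trees obtained by joining $T_1,\dots,T_q$ under a new root with data $(D_r,l)$.
In both cases the new amplitude is $s_r^{2-2q}\prod A_{T_i}$, and by
\eqref{vol} the new volume is $L^{-1}\prod\vol T_i$. Hence
$$
W_{r+1}\lesssim\frac{s_r}{L}\sum_{q\ge1}\Big(\frac{W_r}{s_r}\Big)^q
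\lesssim\frac{W_r}{L},
$$
which proves the claim.

The number of possible harmonics is $\lesssim\delta^{-N}$. By \eqref{single},
the points where \eqref{res} holds for one of them at $r=\bar r-1$ have measure
$\lesssim\delta^{-N}D_{\bar r-1}\le1/L$. We discard these points too. At the
remaining ones, $f^{(\bar r)}=0$.

\subsection{Construction of the invariant tori}\label{sub:kam}

We only need the classical KAM theorem with polynomial dependence on its data.
The next statement follows from the explicit estimates in
\cite[Theorems 1 and 4]{ck}.

\medskip\noindent{\bf Classical KAM theorem.} {\it For each $d\ge2$ there is
$c_d$ such that the following holds for all large $\Theta$. Let
$\mathcal B\subset\R^d$ be a cube of side $\Theta^{-4}$. Let $K(y)+P(y,\phi)$
be real-analytic on the complex $\Theta^{-1}$-neighbourhood of
$\mathcal B\times\T^d$, with $\|K''\|,\|(K'')^{-1}\|\le\Theta$ and
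$|P|\le\Theta^{-c_d}$. Then all but a fraction $\Theta^{-1}$ of
$\mathcal B\times\T^d$ lies on analytic invariant tori, which are contained in
that neighbourhood and carry Diophantine linear flows.}

\medskip
Discard a fixed neighbourhood, of small measure, of the hypersurface in
Lemma~\ref{lem:nd}. In the rest of the argument, the exponents $C$ do not
depend on $M$. We have $\Hs^{(\bar r)}=Z^{(\bar r)}+O(\mu^M)$ on a domain whose
radii are at least $\mu^C$.

Diagonalize $\As^{(\bar r)}$, and let $\sigma_a$ again denote the squared
moduli of the coordinates. By \eqref{coef} and Lemma~\ref{lem:nd}, one Birkhoff
step replaces the terms of weight $2$ by their average $q(I,\sigma)$. Its
divisors are at least $c\eps/\delta$, and its generating function is
independent of $\lambda$. We obtain
$$
\omega(x_Q)\cdot I+\delta\,\Omega^{(\bar r)}\cdot\sigma+q(I,\sigma)
+O\big(\mu^{-C}(|I|+|\zeta|^2)^3\big)+O(\mu^M).
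$$
All our transformations preserve the form of the angular momentum. We fix its
value and use it to eliminate $\sigma_0$, which leaves $2N-1$ degrees of
freedom. With $y_a=\sqrt\eps\,\sigma_a$, the constraint reads
$$y_0=(\sqrt\eps/\delta)\sum_jI_j-\sum_{a\ge1}y_a+\text{const}.$$
By \eqref{L} and \eqref{coef}, the Hessian of the reduced $q$ with respect to
$(I,y_1,\dots,y_{N-1})$ is $\operatorname{diag}(-3/m_j)\oplus B+o(1)$. So, in
the canonical actions $(I,\delta\sigma_a)$, the Hessian and its inverse are
bounded by $\mu^{-C}$.

Put $\varrho=\mu^{M/3}$, and work where $|I|\le\delta\varrho$ and all the
$\sigma_a$ are comparable to $\varrho$. Divide the actions by $\delta\varrho$
and the Hamiltonian by $(\delta\varrho)^2$. The Hessian is unchanged, while the
remainder becomes $O(\mu^{M/3-C})$ on a complex domain of fixed size. If $M$ is
large enough, in terms of $N$ and $\eta$, the KAM theorem applies. It does so
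for an interval of values of the angular momentum. The eliminated angle is
recovered by a quadrature along a Diophantine flow, so the unreduced solutions
are quasi-periodic too.

On these solutions the mean value of $\dot\lambda$ is
$\omega(x_Q)+O(\mu^{M/3-C})$, and $|x-x_Q|=o(\mu)$. By \eqref{move} and
\eqref{l1}, the Lie transformations move $I$ and $\zeta$ by $o(\sqrt\eps)$.
Finally, $\delta\sqrt\eps=\sqrt\mu$. We have proved the first of our two main
results.

\begin{theorem}\label{thm:N}
Let $N\ge2$, $m_1,\dots,m_N>0$ and $\eta,\gamma>0$, and let
$X\subset\{x_1>\dots>x_N\}$ be a closed cube. There is $\delta_0>0$ such that,
whenever
$$0<\delta<\delta_0,\qquad 0<\mu\le\delta^{4+\eta},$$
the following holds for all $x\in X$ outside a set of measure at most $\gamma$.
The planar $(1+N)$-body problem \eqref{ham} has a set of positive Lebesgue
measure of initial conditions whose solutions are quasi-periodic, have mean
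motions within $\mu$ of $1+\delta x_j$, and satisfy
$$
e_j(t)\le\sqrt\mu,\qquad|a_j(t)-a_j(0)|\le\sqrt\mu
\qquad\text{for all }t\in\R,\ j=1,\dots,N .
$$
\end{theorem}

\section{The exact threshold for systems with two planets}\label{sec:2}

From now on $N=2$ and $\mu\le\delta^{3+\eta}$. We put
$$x_{12}=x_1-x_2,\qquad u=\mu/\delta^3,\qquad
\kappa=u^2/\delta=\mu^2/\delta^7 .$$

\subsection{Reduction of the angular momentum and of the energy}

Let $\psi=\lambda_1-\lambda_2$, $\xi=\zeta e^{-i\lambda_2}$ and $S=|\xi|^2$.
After a real orthogonal change of $\xi$, the quantity $E$ of
Lemma~\ref{lem:hill} equals $c_0\xi_1$, where $c_0^2=2/m_1+2/m_2$. We give the
angular momentum and the energy the values they take on the unperturbed
circular orbits with mean motions $n(x)$. That is, $I_2=\delta S-I_1$ and
$\Hs=0$. With $\psi$ as time, the equations are
$d\xi/d\psi=-i\partial_{\bar\xi}\Ks$, where $\Ks=-I_1/\delta$. Since
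$$
h(I_1,\delta S-I_1)=x_{12}I_1+S-\tfrac34c_0^2I_1^2+o(1),
$$
and $\eps F=O(u)$, the implicit function theorem gives
$\Ks=\delta^{-1}H_0(S)+uG_0(S,\psi)+uG(\xi,\psi)$ for $|\xi|<c$. The first term
is the solution for $F=0$, and the first two form the solution for $F=F^0$. We
have $G_0=O(1/(\delta+|\psi|))$ and $G=(1+O(u))(F-F^0)/v(S)$, where $v$ is the
unperturbed value of $\dot\psi$, so $v(0)=x_{12}$.

A rotation of $\xi$ by an angle $O(u\log\delta)$, depending on $S$ and $\psi$,
replaces $G_0$ by its average. We absorb this average in $H_0$. Keeping the
same symbols, we have
\begin{equation}\label{K}
\Ks=\delta^{-1}H_0(S)+uG(\xi,\psi),\qquad
|G|\le\frac{C\delta}{(\delta+|\psi|)^2},
\end{equation}
for complex $x$ and $\psi$ as in Lemma~\ref{lem:hill}. With
$\nu=H_0'(0)/\delta$,
\begin{equation}\label{H0}
\delta\nu\to1/x_{12},\qquad H_0''(0)\to-\tfrac32c_0^2/x_{12}^3 .
\end{equation}

We call a function \emph{invariant} if it is unchanged by
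$\xi\mapsto e^{i\theta}\xi$. In this Section $\avg\cdot$ is the average over
$\theta$ and $\psi$. As in \eqref{sec},
\begin{equation}\label{Gav}
\avg G\to(\text{function of }S)-c_1(S)|\xi_1|^2-c_2(S)|\xi_1|^4+O(|\xi_1|^6),
\end{equation}
where $c_1(0)$ and $c_2(0)$ are non-zero, and positive for real $x$.

Write the linear part of $G$ as $\ell(\psi)\cdot\bar\xi+\text{c.c.}$ By
\eqref{kernel}, $\int|\ell_2|\,d\psi\to0$. With $d=\frac23x_{12}$, we also get
\begin{equation}\label{kick}
\int_{-\pi}^{\pi}e^{i\nu\psi}\ell_1\,d\psi\to
-\frac{c_0m_1m_2}{x_{12}}\int_\R
\frac{e^{i\tau/x_{12}}(d/2-i\tau)}{(d^2+\tau^2)^{3/2}}\,d\tau=-\mathfrak k,
\end{equation}
where
$\mathfrak k=c_0m_1m_2\big(2K_0(\tfrac23)+K_1(\tfrac23)\big)/x_{12}^2>0$, and
$K_0,K_1$ are modified Bessel functions. This is the classical eccentricity
kick of the encounter map \cite{hp,dqt}.

Put $w=\xi/u$. Bounded values of $w$ correspond to eccentricities of order
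$\mu/\delta^2$, the size of one kick. Fix $R_0>0$. A \emph{random nearly
circular initial condition} is defined by taking $x$ uniformly in $X$, the
planets at opposition ($\psi=-\pi$), and $w$ uniformly in the ball
$|w|\le R_0$ of $\C^2$.

\subsection{Birkhoff normal form around the periodic orbit}\label{sub:bnf}

In Subsections~\ref{sub:bnf}--\ref{sub:tori} we assume
$\mu\le\delta^{7/2+\eta}$. Then $b=\sqrt\kappa$ satisfies $\mu\le b\le\mu^{c}$.
In the variable $Y=\xi/\sqrt\delta=bw$, the Hamiltonian on $|Y|\le1$ is
$$
\nu|Y|^2+H_1(|Y|^2)+bP(Y,\psi),\qquad
H_1(S)=\tfrac12H_0''(0)S^2+O(\delta S^3).
$$
Here $P=\delta^{-1/2}\big(G(\sqrt\delta\,Y,\psi)-G(0,\psi)\big)$, so
$\sup_Y|P|$ has bounded $L^1$ norm in $\psi$.

Suppose that $\dist(m\nu,\Z)\ge\gamma'>0$ for $1\le m\le M$, where $\nu$ may be
complex. The Green function of $\partial_\psi+im\nu$ is
$e^{-im\nu\psi}/(1-e^{-2\pi im\nu})$ on $[0,2\pi]$. It is bounded in terms of
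$\gamma'$ for $0<|m|\le M$. So these operators, and also $\partial_\psi$ on
functions of zero mean, have bounded inverses from $L^1$ to $L^\infty$. This
holds on each line $\Im\psi=\text{const}$ of the strip $|\Im\psi|<c\delta$.

The usual construction therefore works, uniformly in $\delta$, if Hamiltonians
are measured in $L^1$ and generating functions in $L^\infty$. A contraction
argument gives a periodic orbit $Y=O(b)$, which we move to the origin. We then
normalize the degrees $2,\dots,M$ in turn. In each degree, an averaging step
reduces the unwanted terms by a factor $O(b)$, so the iteration converges. The
Hamiltonian becomes $Z(Y)+O(\delta^{-1}|Y|^{M+1})$, where $Z$ is an invariant
polynomial independent of $\psi$. Coefficient by coefficient, up to degree $M$,
\begin{equation}\label{Z}
Z=\nu|Y|^2+H_1(|Y|^2)+O(b).
\end{equation}
Its quadratic and quartic parts $Z_2,Z_4$ are holomorphic in $x$. They do not
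depend on $M$, and their construction requires only the conditions with
$m\le4$.

Let $\alpha$ be the difference of the two eigenvalues of $Z_2$. We claim that
\begin{equation}\label{alpha}
|\alpha|\ge c(\kappa+u)\qquad\text{for real }x .
\end{equation}
Indeed, the periodic orbit is $Y=b(w^0(\psi)+o(1))$, where $w^0$ is the
periodic solution of $dw/d\psi=-i\nu w-i\ell$. Thus $w^0_2=o(1)$. By
\eqref{kick}, $e^{i\nu\psi}w^0_1$ is asymptotically constant on each side of
$\psi=0$, with a jump of modulus $\mathfrak k$. So $\avg{|w^0_1|^2}\ge c$. The
quadratic part of the Hamiltonian along the periodic orbit is $\nu|Y|^2$ plus
$$
\kappa H_0''(0)\big(|w^0|^2|Y|^2+2(\Re\,Y\cdot\bar w^0)^2\big)+uG_2(Y,\psi)
+o(\kappa+u),
$$
where $G_2$ is the quadratic part of $G$ and the error is measured in $L^1$.
Normalization replaces this by its average, up to $O((\kappa+u)^2)$. Apart from
a multiple of $|Y|^2$ and an error $o(\kappa+u)$, the average is
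$$\big(\kappa H_0''(0)\avg{|w^0_1|^2}-uc_1(0)\big)|Y_1|^2 .$$
Both contributions are negative, which proves \eqref{alpha}.

\subsection{A lower bound for the twist}

If $\alpha\ne0$, diagonalize $Z_2$ and average $Z_4$ over both arguments. Let
$\Ts(x)$ be the Hessian determinant of the result with respect to the two
actions. In our range of masses, first order perturbation theory need not give
the leading term of $\Ts$ for real $x$. It does so for complex $x$, and this is
enough.

\begin{lemma}\label{lem:twist}
For every $\gamma>0$ there is $C_1$ such that, for $\delta$ small,
$|\Ts(x)|\ge\mu^{C_1}$ for all $x\in X$ outside a set of measure $\gamma$.
\end{lemma}

\begin{proof}
We first clear the denominators. Invariant polynomials can be written in terms
of $S=|Y|^2$ and the Hopf vector
$\mathbf n=(|Y_1|^2-|Y_2|^2,\,2\Re Y_1\bar Y_2,\,2\Im Y_1\bar Y_2)$, which
satisfies $\mathbf n\cdot\mathbf n=S^2$. Thus
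$$
Z_2=\text{const}\cdot S+\mathbf a\cdot\mathbf n,\qquad
Z_4=q_0S^2+S\,\mathbf q\cdot\mathbf n+\mathbf n\cdot\mathsf Q\mathbf n,
$$
with $\mathsf Q$ symmetric and traceless. Here
$\alpha^2=4\,\mathbf a\cdot\mathbf a$. Averaging about the axis $\mathbf a$
shows that $\Ts$ is a constant multiple of
$$
3q_1(2q_0-q_1)-\frac{(\mathbf q\cdot\mathbf a)^2}{\mathbf a\cdot\mathbf a},
\qquad q_1=\frac{\mathbf a\cdot\mathsf Q\mathbf a}{\mathbf a\cdot\mathbf a}.
$$
So $\alpha^4\Ts$ is a polynomial in $\mathbf a,q_0,\mathbf q,\mathsf Q$. It is
holomorphic in $x$, and bounded, where $\dist(\nu,\Z/12)\ge\gamma'$.

Next take a complex $x$ with $\Im(\delta\nu)$ equal to a small positive
constant. Then $\Im H_0'(S)$ is bounded below on a fixed ball $|\xi|<c$. On
that ball we can average \eqref{K} directly, using the exact frequency
$H_0'(S)/\delta$. All the Green functions are uniformly bounded, so each step
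gains a factor $O(u)$. Since $u^7\le\mu$, a bounded number of steps gives an
invariant autonomous Hamiltonian
$$\delta^{-1}H_0(S)+u\avg G+O(u^2),$$
up to a remainder smaller than any prescribed power of $\mu$. These changes of
variables are close to the identity also in the variable $Y$. So they do not
alter the Birkhoff invariants of the periodic orbit. By \eqref{Gav}, $|\alpha|$
is comparable to $u$, and the eigenvectors are within $o(1)$ of the coordinate
axes. In the actions $(|\xi|^2,|\xi_1|^2)$, the Hessian of the averaged quartic
part is
$$
\begin{pmatrix}\delta^{-1}(H_0''(0)+o(1))&O(u)\\
O(u)&-2u(c_2(0)+o(1))\end{pmatrix}.
$$
Passing to $Y$ multiplies it by $\delta$. Hence, at such a point,
$|\alpha^4\Ts|\ge c\delta u^5\ge\mu^6$.

Finally, fix $x_2$. By \eqref{H0} we can use $\delta\nu$ as a complex
coordinate in place of $x_1$. Cover the real range by the middle halves of the
diameters of a bounded number of upper half-discs of fixed radius. From one of
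these half-discs, remove the small discs $\dist(\nu,\Z/12)\le\gamma'$. Let
$\mathcal E$ be the set of the remaining points of the middle half where
$|\alpha^4\Ts|<\mu^{C_1}$. Consider the harmonic measure of the perforated
domain, seen from the midpoint of the vertical radius. Since
$\log|\alpha^4\Ts|$ is subharmonic, $\mathcal E$ has harmonic measure at most
$7/C_1$ for $\delta$ small.

In the upper half-plane, Brownian motion started on a semicircle exits through
its diameter with probability $1/2$. So the small discs are hit with total
probability $O(\gamma')$. The harmonic measure of $\mathcal E$ is therefore at
least $c|\mathcal E|-C\gamma'$, and $|\mathcal E|\le C(\gamma'+1/C_1)$, with
$C$ independent of $\gamma'$ and $C_1$. Since $|\alpha|\le1$, the Lemma
follows.
\end{proof}

\subsection{Invariant tori below the threshold}\label{sub:tori}

Fix $\gamma>0$, then $C_1$ as in Lemma~\ref{lem:twist}, and then a large $M$.
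For $\gamma'$ small, the non-resonance conditions up to order $M$ exclude a set
of $x$ of measure at most $\gamma$. Take one of the remaining real $x$, with
$|\Ts(x)|\ge\mu^{C_1}$.

Diagonalize $Z_2$ and return to the scale $w=Y/b$. The initial conditions lie
in a bounded polydisc, because $w^0$ is bounded. On that polydisc, by
\eqref{Z}, the normal form is
$$(\text{function of }|w|^2)+\alpha|w_1|^2+O(b^3),$$
where the last term is invariant and starts at degree $4$. By \eqref{alpha},
$|\alpha|\ge cb^2$. We average over the relative argument of $w_1$ and $w_2$.
The generating functions commute with $|w|^2$, so each step gains a factor
$O(b)$. After $M$ steps the Hamiltonian is
$$
\Ks=\mathfrak h(J_1,J_2)+O(\delta^{-1}b^{M-1}),\qquad J_i=|w_i|^2 .
$$
Here $\mathfrak h$ is a polynomial of bounded degree, its derivatives of order
at least $2$ are bounded, and $\det\mathfrak h''(0)=\kappa^2\Ts$. By the Remez
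inequality, outside a part of the polydisc of arbitrarily small fixed measure,
the $J_i$ are bounded below and $|\det\mathfrak h''|\ge\mu^{C_1+5}$ for
$\delta$ small. This exponent does not depend on $M$.

Let $p$ be the momentum conjugate to $\psi$. The Hamiltonian $\exp(p+\Ks)$ has
the same orbits as $p+\Ks$, up to a constant rescaling of time. Its integrable
part has Hessian determinant $e^{3(p+\mathfrak h)}\det\mathfrak h''$. We apply
the KAM theorem on small cubes covering the good actions with
$|p+\mathfrak h|\le1$. We can take for $\Theta$ a power of $1/\mu$ independent
of $M$, so its hypothesis holds if $M$ was chosen large enough.

Projecting along $p$, we get invariant tori that fill all but a small part of
the product of the polydisc with the circle of $\psi$. The flow preserves the
measure in $w$, so the same is true on the section $\psi=-\pi$. On these tori
$w$ is bounded independently of $\delta$ and $\mu$. The physical time and
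$\lambda_2$ are recovered by quadratures along a Diophantine flow, so the
solutions of \eqref{ham} are quasi-periodic. As $\gamma$ is arbitrary, this
proves part (i) of Theorem~\ref{thm:2} below.

\subsection{Random walk of the eccentricity above the threshold}

We now let $\kappa\to\infty$, still with $u\le\delta^\eta$. We first improve
the decay of $G$ away from conjunction. At fixed $\psi$, remove the
non-invariant part of $uG$ by one averaging step along the flow of
$\delta^{-1}H_0(S)$. The generating function is
$O(u\delta^2/(\delta+|\psi|)^2)$, and its $\psi$-derivative is bounded by
Cauchy's estimate. Thus $G$ is replaced by an invariant term obeying the bound
in \eqref{K}, plus a term $O(\delta^2/(\delta+|\psi|)^3)$. The linear
coefficient $\ell$ becomes $i\ell'/\nu$, up to $O(u)$ in $L^1$. An integration
by parts shows that $\int e^{i\nu\psi}\ell\,d\psi$ has the same limit as
before. At $\psi=\pm\pi$, this change of the variable $w$ is within
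$O(\delta^2)$ of the identity in $C^1$, and $\kappa\delta^2\to0$.

The unperturbed flow is $w\mapsto e^{-i\psi\Phi(|w|^2)}w$, where
$\Phi(s)=H_0'(u^2s)/\delta$. On bounded sets,
$$\Phi(0)=\nu,\qquad\Phi'=\kappa\,(H_0''(0)+o(1)),\qquad\Phi''=o(\kappa).$$
Let $\mathcal R$ be this flow at time $\pi$. By variation of constants, the map
from one opposition to the next is $\mathcal R\circ\mathcal M\circ\mathcal R$.
Here $\mathcal M$ is generated, for $-\pi\le\psi\le\pi$, by the perturbation
composed with the unperturbed flow. On bounded sets, and up to a function of
$\psi$, this Hamiltonian differs from
$e^{i\nu\psi}\ell\cdot\bar w+\text{c.c.}$ by a term whose $C^2$ norm has
integral at most
$$
Cu+C\int_{-\pi}^{\pi}\frac{\delta^2\,(u+\kappa|\psi|+\kappa^2\psi^2)}
{(\delta+|\psi|)^3}\,d\psi
\le C\big(u+\kappa\delta+\kappa^2\delta^2|\log\delta|\big).
$$
This tends to zero, because $\kappa\delta=u^2$. By \eqref{kick},
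$$\mathcal M(w)\longrightarrow w+(i\mathfrak k,0)
\qquad\text{in $C^1$ on bounded sets.}$$

Call \emph{near-circle} a curve $w(\theta)$, $0\le\theta\le2\pi$, carrying the
uniform measure in $\theta$, which is within $o(1)$ of $e^{i\theta}w^*$ in
$C^1$. We require $w^*$ to be bounded and $|w_1^*|$ to be bounded below. Up to
an arbitrarily small mass, the initial distribution is a mixture of
near-circles, and so is its image under the first $\mathcal R$.

Take a near-circle. The function $|\mathcal M(w(\theta))|^2$ is $C^1$-close to
a sinusoid of amplitude $2\mathfrak k|w_1^*|$. Discard small fixed
neighbourhoods of the two critical points of this sinusoid. On the rest, the
first component of $\mathcal M(w(\theta))$ stays away from zero. Moreover, the
$\theta$-derivative of $\kappa^{-1}\Phi(|\mathcal M(w(\theta))|^2)$ is
uniformly close to a continuous function which is bounded away from zero.

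Cut this remaining set into intervals on which $\Phi$ changes by exactly $1$.
They have length $O(1/\kappa)$, and the leftover pieces have total length
$o(1)$. After an affine reparametrization, the image of each interval under
$\mathcal R^2\circ\mathcal M$ is again a near-circle. Up to a common phase, its
base point is $e^{i\theta}w^*+(i\mathfrak k,0)$, for any $\theta$ in the
interval.

We can repeat this any fixed number of times, and $\mathcal R$ preserves
$|w_1|$. So the successive values of $|w_1|$ converge in law to the Markov
chain $\varrho\mapsto|\varrho e^{i\theta}+\mathfrak k|$, with $\theta$ uniform.
This chain is the distance from the origin of a planar random walk with steps
of length $\mathfrak k$, which is almost surely unbounded. Finally, the
relative eccentricity
$e_{\rm rel}=|e_2e^{i\varpi_2}-e_1e^{i\varpi_1}|$ equals
$(\mu/\delta^2)(c_0|w_1|+o(1))$. This completes the proof of our second main
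result.

\begin{theorem}\label{thm:2}
Consider the planar three-body problem \eqref{ham} with arbitrary $m_1,m_2>0$,
and a random nearly circular initial condition. Put
$$e_*=\frac{\delta^2}{\mu}\,\sup_t\,\max\{e_1(t),e_2(t)\}.$$
Fix $\eta>0$ and let $\delta\to0$.
\begin{itemize}
\item[(i)] If $\mu\le\delta^{7/2+\eta}$, the probability that the solution is
quasi-periodic and lies on a KAM torus tends to $1$. Moreover, $e_*$ is bounded
in probability: for each $\gamma>0$ there is $C$ such that
$\operatorname{Prob}(e_*>C)\le\gamma$ for all small $\delta$.
\item[(ii)] If $\mu/\delta^{7/2}\to\infty$ and $\mu\le\delta^{3+\eta}$, then
$e_*\to\infty$ in probability. More precisely, given $x$, the values of
$\delta^2e_{\rm rel}/\mu$ at the successive oppositions converge, in the sense
of finite-dimensional distributions, to the distance from the origin of a
planar random walk. Its steps have independent uniform directions and length
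$$
\frac{2(m_1+m_2)\big(2K_0(2/3)+K_1(2/3)\big)}{(x_1-x_2)^2}.
$$
\end{itemize}
Thus the critical spacing has exponent $2/7$ as a function of the mass.
\end{theorem}

\end{document}
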